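\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=2.5cm]{geometry}
\usepackage{hyperref}

\newtheorem{thmA}{Theorem}
\renewcommand{\thethmA}{\Alph{thmA}}
\newtheorem{corA}[thmA]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\bt}{b^{(2)}}
\newcommand{\Prob}{\operatorname{Prob}}
\newcommand{\Mod}{\operatorname{Mod}^{\pm}_g}

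\begin{document}

\title{Measure equivalence and subgroups with \\ vanishing first $\ell^2$-Betti number}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the maximal non-amenable subgroups with vanishing first $\ell^2$-Betti number are invariants of measure equivalence, for arbitrary countable groups. Moreover, Gaboriau's proportionality principle holds separately for each measure equivalence class of such subgroups. The main step shows that, in the orbit relation of a free action, every nowhere amenable subrelation with vanishing first $\ell^2$-Betti number is carried by subgroups with the same two properties. As an application, every group measure equivalent to a free product $\mathrm{SL}_3(\Z) * K$ contains a finite extension of a lattice in $\mathrm{SL}_3(\R)$, whatever the countable group~$K$.
\end{abstract}

\section{Introduction}

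By a theorem of Gaboriau \cite{Gab}, measure equivalent groups have proportional $\ell^2$-Betti numbers. This is one of the few tools in measured group theory that apply to every countable group. It was recently used by Fournier-Facio and Sauer \cite{FFS} to tell apart a continuum of simple Kazhdan groups of finite rational cohomological dimension. Much less can be said in general about subgroups. A measure equivalence between $G$ and $H$ turns a subgroup of $H$ into a subrelation of an orbit relation of $G$, and a subrelation need not have anything to do with a subgroup. For instance, the orbit relation of a suitable action of any non-amenable group contains that of a free action of $F_2$ \cite{GL}.

We show that the subgroups singled out by the first $\ell^2$-Betti number can always be recovered. All groups in this paper are countable. We call a group \emph{rigid} if it is non-amenable and its first $\ell^2$-Betti number vanishes. Examples are infinite groups with property $(T)$, non-amenable products of two infinite groups, and fundamental groups of closed hyperbolic $3$-manifolds. We denote by $\cP(G)$ the set of maximal rigid subgroups of $G$, on which $G$ acts by conjugation. The index $c$ of a measure equivalence from $G$ to $H$ is normalised so that $\bt_n(H) = c\,\bt_n(G)$.

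\begin{thmA}
\label{main}
Let $G$ and $H$ be measure equivalent with index $c$.
\begin{enumerate}
\item Every maximal rigid subgroup of $G$ is measure equivalent to a maximal rigid subgroup of $H$, and conversely.
\item For every measure equivalence class $\cC$ and every $n \in \N$,
\[\sum_{[Q] \in \cP(H)/H,\ Q \in \cC} \bt_n(Q) \;=\; c \sum_{[P] \in \cP(G)/G,\ P \in \cC} \bt_n(P).\]
\end{enumerate}
\end{thmA}

There is no finiteness or geometric assumption on either group. When $G$ is itself rigid, the statement is Gaboriau's theorem, so its content lies in the case $\bt_1(G) > 0$. A more precise version, which describes the couplings between the subgroups, is Theorem~\ref{coupling}. It follows from a result about a single group.

\begin{thmA}
\label{main relations}
Let $G$ act freely on a standard $\sigma$-finite measure space $X$, preserving the measure. Let $\cS$ be a Borel subrelation of the orbit relation, defined on a subset $A \subset X$ of finite positive measure. Suppose that $\cS$ is nowhere amenable and that $\bt_1(\cS) = 0$. Then there is a Borel map $\Pi \colon A \to \cP(G)$, unique up to null sets, such that
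\[\Pi(gx) = g\,\Pi(x)\,g^{-1} \quad \text{for almost every } (x, gx) \in \cS.\]
In particular, $A$ is a countable union of pieces on each of which $\cS$ is contained in the orbit relation of a rigid subgroup of $G$.
\end{thmA}

One consequence is that a condition on subgroups controls all measurable subgroups as well. Measure embeddings are recalled in Section~\ref{section ME}.

\begin{corA}
\label{no rigid}
For a group $G$, the following are equivalent.
\begin{enumerate}
\item Every non-amenable subgroup of $G$ has positive first $\ell^2$-Betti number.
\item Every non-amenable group that measure embeds into $G$ has positive first $\ell^2$-Betti number.
\item For every free probability measure preserving action of $G$, every nowhere amenable subrelation of the orbit relation has positive first $\ell^2$-Betti number.
\end{enumerate}
In particular, the first condition is invariant under measure equivalence.
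\end{corA}

Theorem~\ref{main} also carries the known superrigidity theorems into free products. Recall that $Q < H$ is \emph{almost malnormal} if $Q \cap hQh^{-1}$ is finite for all $h \in H \setminus Q$. We write $\Mod$ for the extended mapping class group of the closed orientable surface of genus $g$.

\begin{corA}
\label{free factors}
Let $P$ be a rigid group, let $K$ be any group, and let $H$ be measure equivalent to $P * K$. Then $H$ has an almost malnormal subgroup $Q$ that is measure equivalent to $P$. Moreover:
\begin{enumerate}
\item If $P$ has property $(T)$, then so does $Q$.
\item If $P$ is a lattice in a connected centre-free simple Lie group $L$ of real rank at least $2$, then $Q$ maps with finite kernel onto a lattice in $\operatorname{Aut}(L)$.
\item If $P = \Mod$ with $g \geq 3$, then $Q$ maps with finite kernel onto a finite-index subgroup of $P$.
\end{enumerate}
\end{corA}

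The first item applies to the groups of \cite{FFS}. The third one forces arithmetic restrictions on the $\ell^2$-Betti numbers throughout a measure equivalence class, again without finiteness assumptions.

\begin{corA}
\label{rational}
Let $g \geq 3$, and let $H$ be measure equivalent to $\Mod * \Z$. If the finite subgroups of $H$ have bounded order, then all $\ell^2$-Betti numbers of $H$ are rational. If $H$ is torsion-free, then $\bt_1(H)$ is an integer.
\end{corA}

The closest earlier results are the Bass--Serre rigidity theorems of Ioana--Peterson--Popa \cite{IPP}, Chifan--Houdayer \cite{CH} and Alvarez--Gaboriau \cite{AG}, which match the factors of two given free product decompositions. When $G$ is a free product of rigid groups, a statement like Theorem~\ref{main relations} comes from \cite{AG}. For such $G$ one could also approach Theorem~\ref{main} through Furman's method of self-couplings \cite{Fur}. In those arguments the subgroups are supplied in advance by a tree, whereas here they have to be found. The elementary theory of maximal rigid subgroups goes back to Peterson--Thom \cite{PT}. Its counterpart for von Neumann algebras is the theory of maximal rigid subalgebras of de~Santiago--Hayes--Hoff--Sinclair \cite{dSHHS}.

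\medskip

We replace the tree by an affine action of $G$ on $\ell^2(G)$. A subrelation as in Theorem~\ref{main relations} has a fixed point in the measurable sense, that is, an equivariant map to $\ell^2(G)$. The difficulty is that the distribution of this map could be diffuse, and then no point stabiliser would see the subrelation. We show that this only happens for amenable subrelations. Given a point $\xi$, we observe it many times with Gaussian noise, and let $\xi'$ be a sample from the resulting posterior distribution. Because the posterior forgets the prior, this procedure is asymptotically equivariant. If the distribution is diffuse, then $\xi' \neq \xi$, and normalising $|\xi - \xi'|^2$ produces Reiter functions. A second application of the same argument yields stabilisers that are themselves rigid.

Let us be explicit about what is not proved here. We do not settle the question of Grabowski recalled in \cite{FFS}, whether a group of type $FP_{n+1}(\mathbb{Q})$ can have irrational $n$-th $\ell^2$-Betti number. Corollary~\ref{rational} only concerns particular measure equivalence classes. Nor do we know whether, for $n \geq 2$, the number $\bt_n(G)$ is always the sum of the $\bt_n(P)$ over $[P] \in \cP(G)/G$: see Remark~\ref{sum formula}.

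\section{Rigid subgroups}

We begin with the basic properties of $\cP(G)$. They are variations on \cite[Sections 5 and 7]{PT}, and we include the short proofs. All Hilbert spaces are real, and $\lambda$ denotes the left regular representation. By an \emph{affine action} of $G$ we always mean an action on $\ell^2(G)$ of the form
\[g \cdot \xi = \lambda(g)\xi + b(g),\]
so that $b$ is a $1$-cocycle. An infinite subgroup of $G$ has at most one fixed point, since it fixes no non-zero vector under $\lambda$.

\begin{proposition}[{\cite[Corollary 2.4]{PT}}]
\label{cohomology}
A non-amenable group is rigid if and only if each of its affine actions has a fixed point.
\end{proposition}

\begin{lemma}
\label{subgroup fixed point}
A rigid subgroup $P < G$ has a unique fixed point in every affine action of $G$.
\end{lemma}

\begin{proof}
Decompose $\ell^2(G) = \bigoplus_t \ell^2(Pt)$. By Proposition~\ref{cohomology}, the components of $b|_P$ have the form $b_t(s) = \xi_t - \lambda(s)\xi_t$. Since $P$ is non-amenable, there are a finite set $F \subset P$ and a constant $M$ such that $\|\xi_t\|^2 \leq M \sum_{s \in F} \|b_t(s)\|^2$ for all $t$. So $\sum_t \xi_t$ converges, and it is fixed by $P$.
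\end{proof}

\begin{proposition}
\label{maximal}
Every rigid subgroup of $G$ is contained in a unique element of $\cP(G)$. The elements of $\cP(G)$ are self-normalising, and distinct ones have finite intersection. The set $\cP(G)$ is countable.
\end{proposition}

\begin{proof}
Let $P$ be rigid, and let $L$ be generated by all rigid subgroups containing $P$. In an affine action of $L$, each of these has a fixed point, which must be the fixed point of $P$. So $L$ is rigid, which proves the first statement.

Now let $P, P' \in \cP(G)$. In an affine action of the normaliser of $P$, the unique fixed point of $P$ is a global fixed point. So the normaliser is rigid and equals $P$. If $P \cap P'$ is infinite, then $P$ and $P'$ have the same fixed point in every affine action of $\langle P, P' \rangle$. So this group is rigid, and $P = P'$. Finally, each $P \in \cP(G)$ contains an infinite finitely generated subgroup, and this subgroup determines $P$.
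\end{proof}

In particular, maximal rigid subgroups are almost malnormal.

\section{Equivalence relations}

We refer to \cite{KM} and \cite{Gab} for background. Throughout this section and the next two, $G$ acts freely on a standard $\sigma$-finite measure space $(X, \mu)$, preserving $\mu$, with orbit relation $\cR_G$. A \emph{subrelation} is a Borel equivalence relation $\cS \subset \cR_G$ on a Borel set $A \subset X$ with $0 < \mu(A) < \infty$. We discard null sets freely. A Borel map $\phi$ from $A$ to a $G$-space is \emph{$\cS$-equivariant} if $\phi(gx) = g\phi(x)$ whenever $(x, gx) \in \cS$.

We fix finite symmetric sets $F_1 \subset F_2 \subset \cdots$ with union $G \setminus \{1\}$, and let $\cG_j$ be the graph on $A$ whose edges are the pairs $(x, sx) \in \cS$ with $s \in F_j$. These graphs have bounded degree, and they exhaust the complete graph on each class. For a function $u$ on the vertices of a graph, $du$ denotes its coboundary.

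\subsection{Amenability}

The relation $\cS$ is \emph{amenable} if there are Borel families of probability measures $\zeta_n^x$ on the classes $[x]_{\cS}$ such that $\|\zeta_n^x - \zeta_n^y\|_1 \to 0$ for almost all $(x, y) \in \cS$. It is \emph{nowhere amenable} if none of its restrictions to sets of positive measure is amenable. The orbit relation of a free probability measure preserving action of a non-amenable group is nowhere amenable \cite[Chapter II]{KM}.

\begin{lemma}
\label{reiter}
Suppose that there are Borel maps $\eta_n \colon A \to \Prob(G)$ such that $\|\eta_n(gx) - g\eta_n(x)\|_1 \to 0$ for almost all $(x, gx) \in \cS$. Then $\cS$ is amenable.
\end{lemma}

\begin{proof}
Enumerate $G = \{g_1, g_2, \ldots\}$. For a class $C$, let $r_C$ be the map from the $G$-orbit of $C$ to $C$ that sends $z$ to $g_i z$, where $i$ is least with $g_i z \in C$. Let $\zeta_n^x$ be the pushforward of $\eta_n(x)$ under $h \mapsto r_{[x]}(h^{-1}x)$. Since $(gh)^{-1}gx = h^{-1}x$, we have $\|\zeta_n^{gx} - \zeta_n^x\|_1 \leq \|\eta_n(gx) - g\eta_n(x)\|_1$ for $(x, gx) \in \cS$.
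\end{proof}

Taking constant maps $\eta_n$ recovers the fact that $\cS$ is amenable if $G$ is. The next lemma is a well-known exhaustion argument, see \cite{Kai, BLS}.

\begin{lemma}
\label{gap}
Suppose that $\cS$ is not amenable. Then there are $i \in \N$, a constant $M$ and a set $A' \subset A$ of positive measure with the following property. For almost every class $C$ and every $u \in \ell^2(C \cap A')$,
\[\|u\|^2 \leq M \|du\|^2,\]
where $du$ is computed in the subgraph of $\cG_i$ induced on $C \cap A'$.
\end{lemma}

\begin{proof}
The measure of a Borel set $E$ of edges is $\frac12 \int \deg_E \, d\mu$. Fix $i$ and put $\varepsilon = 2^{-i}$. Consider the pairs $(U, E)$ of Borel sets $U \subset A$, $E \subset \cG_i$ such that $E$ has measure at most $\varepsilon\mu(U)$, and every component of $\cG_i \setminus E$ that meets $U$ is finite and contained in $U$. These conditions pass to countable increasing unions. So there is a pair $(U_i, E_i)$ that cannot be extended to one in which $U$ has larger measure. Let $A_i = A \setminus U_i$.

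Call a non-empty finite subset $T \subset A_i$ of a class \emph{bad} if fewer than $\varepsilon|T|$ edges of $\cG_i$ join $T$ to $A_i \setminus T$. Choose a maximal Borel family of pairwise disjoint bad sets \cite[Lemma 7.3]{KM}. Adding these sets to $U_i$, and their boundary edges to $E_i$, gives another pair as above. So the union of the family is null, and hence almost no class contains a bad set.

If every $A_i$ is null, let $\zeta_i^x$ be the uniform measure on the component of $x$ in $\cG_i \setminus E_i$. By the Borel--Cantelli lemma, almost every pair of distinct equivalent points is an edge of $\cG_i \setminus E_i$ for all large $i$. Then $\cS$ is amenable, a contradiction. So some $A' = A_i$ has positive measure. Let $D$ bound the degree of $\cG_i$. For a finitely supported function $u$ on $C \cap A'$, the level sets of $u^2$ are not bad, so
\[\varepsilon\|u\|^2 \leq \|d(u^2)\|_1 \leq \sqrt{2D}\,\|u\|\,\|du\|.\]
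The inequality extends to $\ell^2(C \cap A')$ by continuity.
\end{proof}

Note that $C \cap A'$ is then empty or infinite.

\subsection{The first $\ell^2$-Betti number}

We call $\cS$ \emph{rigid} if it is nowhere amenable and $\bt_1(\cS) = 0$. The $\ell^2$-Betti numbers of a group agree with those of the orbit relations of its free probability measure preserving actions \cite[Corollaire 3.16]{Gab}. So such orbit relations of rigid groups are rigid. Moreover, the vanishing of $\bt_1$ passes to invariant subsets, directly from the definition, and to complete sections, by \cite[Th\'eor\`eme 5.3]{Gab}. So rigidity passes to restrictions to sets of positive measure. Apart from this, we only use the following consequence of the definition.

\begin{lemma}
\label{dirichlet}
Suppose that $\bt_1(\cS) = 0$. Then almost every class $C$ has the following property. Let $f \colon C \to \R$ be such that $df$ is square-summable on $\cG_j|_C$ for every $j$. Then for every $j$ there are finitely supported functions $u_n$ on $C$ such that $du_n \to df$ in $\ell^2(\cG_j|_C)$.
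\end{lemma}

\begin{proof}
The flag complexes $\Delta_j$ of the graphs $\cG_j$ are uniformly locally bounded, and they exhaust the full simplex on each class, which is contractible. So by \cite[Section 3]{Gab},
\[\bt_1(\cS) = \sup_j \inf_{k \geq j} \dim_{\cS} \overline{\operatorname{im}}\bigl(\bar H_1^{(2)}(\Delta_j) \to \bar H_1^{(2)}(\Delta_k)\bigr).\]
Let $Z_j(C)$ be the space of square-summable $1$-cycles on $\cG_j|_C$, and let $N_k(C)$ be the closed span of the boundaries of the triangles in $\cG_k|_C$. The dimension in the formula is that of the field of Hilbert spaces $Z_j \ominus (Z_j \cap N_k)$. These fields decrease with $k$, and their intersection has dimension zero. So for almost every $C$, the union of the spaces $Z_j(C) \cap N_k(C)$ is dense in $Z_j(C)$.

Now $df$ is orthogonal to $N_k(C)$ in $\ell^2(\cG_k|_C)$ for each $k$. Therefore its restriction to $\cG_j|_C$ is orthogonal to $Z_j(C)$. The orthogonal complement of $Z_j(C)$ is the closure of the coboundaries of finitely supported functions.
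\end{proof}

\section{A criterion for amenability}

In this section we show that equivariant maps to certain $G$-spaces take only countably many values. We write $B^{(2)}$ for the set of pairs of distinct points of $B$.

\begin{definition}
A standard Borel $G$-space $B$ is \emph{admissible} if the following hold.
\begin{enumerate}
\item[(A1)] There is an equivariant Borel map $\kappa \colon B^{(2)} \to \Prob(G)$.
\item[(A2)] There are a standard Borel $G$-space $Y$ and an injective equivariant Borel map $B \to \Prob(Y)$, $\xi \mapsto p_\xi$, such that all $p_\xi$ are absolutely continuous with respect to one $\sigma$-finite measure on $Y$.
\end{enumerate}
\end{definition}

We will need two examples. The first uses the non-singular Gaussian action associated with an affine action, as studied in \cite{AIM}.

\begin{example}
\label{hilbert}
The space $B = \ell^2(G)$ with any affine action is admissible. For (A1), put
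\[\kappa(\xi, \xi')(h) = \frac{|\xi(h) - \xi'(h)|^2}{\|\xi - \xi'\|^2}.\]
For (A2), let $G$ act on $Y = \R^G$ by the same formula $g \cdot y = \lambda(g)y + b(g)$. Let $p_\xi$ be the law of $\xi + \gamma$, where the coordinates of $\gamma$ are independent standard Gaussians. The map $\xi \mapsto p_\xi$ is injective and equivariant, and each $p_\xi$ is equivalent to $p_0$ by the Cameron--Martin theorem.
\end{example}

Call a countable $G$-set \emph{almost malnormal} if any two distinct points have finite common stabiliser. By (A1), every countable invariant subset of an admissible space is almost malnormal.

\begin{example}
\label{product}
Let $V_1, V_2, \ldots$ be almost malnormal $G$-sets. Then $B = \prod_n V_n$ is admissible. Indeed, $G$ acts on the countable set $V_n^{(2)}$ with finite stabilisers, so there is an equivariant map $\kappa_n \colon V_n^{(2)} \to \Prob(G)$. Put $\kappa(\xi, \xi') = \kappa_n(\xi_n, \xi'_n)$, where $n$ is least with $\xi_n \neq \xi'_n$. For (A2), take $Y = \bigsqcup_n V_n$ with the counting measure, and $p_\xi = \sum_n 2^{-n}\delta_{\xi_n}$.
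\end{example}

The next result is the key to the paper. Its proof rests on Doob's martingale argument for the consistency of Bayesian estimation \cite{Doob}.

\begin{proposition}
\label{criterion}
Let $B$ be admissible, and let $\nu$ be a quasi-invariant probability measure on $B$ without atoms. Then there are Borel maps $\theta_n \colon B \to \Prob(G)$ such that
\[\|\theta_n(g\xi) - g\theta_n(\xi)\|_1 \to 0\]
for all $g \in G$ and $\nu$-almost all $\xi \in B$.
\end{proposition}

\begin{proof}
Let $\xi$ be a random point with law $\nu$. Given $\xi$, let $y_1, y_2, \ldots$ be independent with law $p_\xi$. We denote expectations for this experiment by $\E_\nu$. By the law of large numbers, the sequence $(y_i)$ almost surely determines the values of $p_\xi$ on a countable algebra generating the Borel sets of $Y$. An injective Borel map has a Borel inverse on its image. Hence $\xi$ is almost surely equal to a Borel function of $(y_i)$.

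Fix $n$, write $y = (y_1, \ldots, y_n)$, and let $\nu_y$ be the conditional law of $\xi$ given $y$. Choose jointly Borel densities $p(\xi, \cdot)$ for the measures $p_\xi$. By Bayes' formula, $\nu_y$ is almost surely proportional to $\prod_{i \leq n} p(\cdot, y_i)\,\nu$. So the probability measure
\[K_n^\nu(\xi) = \int_{Y^n} \nu_y \, dp_\xi^{\otimes n}(y),\]
which is well-defined for $\nu$-almost every $\xi$, is absolutely continuous with respect to $\nu$. In particular it has no atoms.

We claim that $K_n^\nu$ is asymptotically equivariant. Fix $g \in G$ and write $\nu' = g^{-1}_*\nu = r\nu$, where $r > 0$ is integrable. Since $\xi \mapsto p_\xi$ is equivariant, translation by $g$ turns the experiment for $\nu'$ into the experiment for $\nu$. Therefore $K_n^\nu(g\xi) = g_*K_n^{\nu'}(\xi)$ almost everywhere, and in total variation norm
\[\|K_n^\nu(g\xi) - g_*K_n^\nu(\xi)\| = \|K_n^{\nu'}(\xi) - K_n^\nu(\xi)\|.\]
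Let $r_n(y) = \E_\nu[r(\xi) \mid y_1, \ldots, y_n]$. This is the density of the law of $y$ in the experiment for $\nu'$ with respect to its law in the experiment for $\nu$. Moreover $\nu'_y = (r/r_n(y))\,\nu_y$. Hence
\begin{align*}
\int_B \|K_n^{\nu'}(\xi) - K_n^\nu(\xi)\| \, d\nu'(\xi)
&\leq \E_{\nu'}\|\nu'_y - \nu_y\|
= \E_\nu\bigl[r_n(y)\,\|\nu'_y - \nu_y\|\bigr] \\
&= \E_\nu \int_B |r - r_n(y)| \, d\nu_y
= \E_\nu|r(\xi) - r_n(y)|.
\end{align*}
Since $\xi$ is a function of $(y_i)$, the last term tends to zero by the martingale convergence theorem. As $\nu'$ is equivalent to $\nu$, it follows that $\|K_n^\nu(g\xi) - g_*K_n^\nu(\xi)\| \to 0$ in $\nu$-measure. After passing to a subsequence, this holds almost everywhere, for all $g$ at once.

Because $K_n^\nu(\xi)$ gives no mass to $\xi$, we can define
\[\theta_n(\xi) = \int_B \kappa(\xi, \xi') \, dK_n^\nu(\xi)(\xi') \in \Prob(G).\]
The equivariance of $\kappa$ gives $\|\theta_n(g\xi) - g\theta_n(\xi)\|_1 \leq \|K_n^\nu(g\xi) - g_*K_n^\nu(\xi)\|$, which finishes the proof.
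\end{proof}

\begin{corollary}
\label{countable}
Let $\cS$ be nowhere amenable and let $B$ be admissible. Then every $\cS$-equivariant map $\phi \colon A \to B$ takes only countably many values outside a null set.
\end{corollary}

\begin{proof}
Let $B_0$ be the union of the orbits of the atoms of $\phi_*\mu$. It is countable. Suppose that $A_1 = \phi^{-1}(B \setminus B_0)$ has positive measure, and let $\nu_1$ be the normalised pushforward of $\mu|_{A_1}$. Let $\nu$ be a convex combination of all translates of $\nu_1$, with positive weights. It is quasi-invariant and has no atoms, so Proposition~\ref{criterion} applies. By Lemma~\ref{reiter} with $\eta_n = \theta_n \circ \phi$, the restriction of $\cS$ to $A_1$ is amenable, a contradiction.
\end{proof}

\section{Rigid subrelations}

We now turn to Theorem~\ref{main relations}. The first step is a measurable version of Lemma~\ref{subgroup fixed point}. No integrability is assumed, so we first construct the fixed point on a set where a spectral gap is available.

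\begin{proposition}
\label{fixed point}
Let $\cS$ be rigid. For every affine action of $G$, there is an $\cS$-equivariant map $\xi \colon A \to \ell^2(G)$ with countable image.
\end{proposition}

\begin{proof}
By Corollary~\ref{countable} and Example~\ref{hilbert}, we only need to construct an equivariant map. By exhaustion, it suffices to do so on an $\cS$-invariant set of positive measure. Let $i, M, A'$ be as in Lemma~\ref{gap}. Replacing $A$ by the $\cS$-saturation of $A'$, we may assume that every class meets $A'$. We may also assume that every class satisfies the conclusions of Lemmas~\ref{gap} and~\ref{dirichlet}.

For $z \in X$, define a function $f_z$ on the orbit $Gz$ by $f_z(kz) = b(k^{-1})(1)$. The cocycle identity gives
\begin{equation}
\label{gradient}
f_z(skz) - f_z(kz) = b(s^{-1})(k) \qquad (s, k \in G).
\end{equation}
So for every class $C \subset Gz$, the coboundary of $f_z|_C$ is square-summable on each $\cG_j|_C$.

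We claim that $f_z$ is the sum of a constant and a square-summable function on $C \cap A'$. Fix $j \geq i$, and let $u_n$ be given by Lemma~\ref{dirichlet}. By Lemma~\ref{gap}, the restrictions of the $u_n$ converge to some $u \in \ell^2(C \cap A')$. Summing along paths shows that $f_z - u$ takes the same value at any two points of $C \cap A'$ that are connected in $\cG_j$. In particular, $du = df_z$ on the subgraph of $\cG_i$ induced on $C \cap A'$. By Lemma~\ref{gap} again, this determines $u$, so $u$ does not depend on $j$. Any two points of $C$ are adjacent in some $\cG_j$, so $f_z - u$ is constant, as claimed.

This constant $L(z, C)$ is the limit of $f_z$ along the infinite set $C \cap A'$, so it depends on $z$ and $C$ in a Borel way. For $x \in A$, define $\xi(x) \in \R^G$ by
\[\xi(x)(k) = L(z, [x]_{\cS}) - f_z(x), \qquad \text{where } z = k^{-1}x.\]
If $(x, gx) \in \cS$, then the pairs $(x, k)$ and $(gx, gk)$ give the same point $z$ and the same class. So by \eqref{gradient},
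\[\xi(gx)(gk) = \xi(x)(k) - b(g^{-1})(k) = \xi(x)(k) + b(g)(gk).\]
That is, $\xi(gx) = \lambda(g)\xi(x) + b(g)$.

It remains to check that $\xi(x)$ is square-summable. For $kz \in C \cap A'$ we have $\xi(kz)(k) = -u(kz)$. Applying Lemma~\ref{gap} and \eqref{gradient}, and summing over all classes $C \subset Gz$, we obtain
\[\sum_{k \in G} \mathbf{1}_{A'}(kz)\,\xi(kz)(k)^2 \leq M \sum_{k \in G} \mathbf{1}_{A'}(kz) \sum_{s \in F_i} b(s^{-1})(k)^2.\]
We integrate over $z \in X$, and substitute $x = kz$ in each term. Since $\mu$ is invariant, this gives
\[\int_{A'} \|\xi(x)\|^2 \, d\mu(x) \leq M\mu(A') \sum_{s \in F_i} \|b(s^{-1})\|^2 < \infty.\]
So $\xi(x) \in \ell^2(G)$ for almost every $x \in A'$, and by equivariance for almost every $x \in A$.
\end{proof}

Proposition~\ref{fixed point} places $\cS$, piece by piece, inside point stabilisers. These might have affine actions of their own without fixed points, so we have to make them as small as possible.

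\begin{proof}[Proof of Theorem~\ref{main relations}]
Consider all $\cS$-equivariant maps $\phi$ from $A$ to almost malnormal $G$-sets. The constant map to a point is one of them. For $g \in G$, let $m_g$ be the infimum of
\[m_g(\phi) = \mu\{x \in A : g\phi(x) = \phi(x)\}\]
over all such maps. Choose a sequence of maps $\phi_n \colon A \to V_n$ such that $\inf_n m_g(\phi_n) = m_g$ for every $g$. By Corollary~\ref{countable} and Example~\ref{product}, the map $\phi = (\phi_n)_n$ takes its values in a countable invariant subset $V \subset \prod_n V_n$. This subset is almost malnormal, and $m_g(\phi) = m_g$ for every $g \in G$.

For $v \in V$ let $A_v = \phi^{-1}(v)$. The restriction of $\cS$ to $A_v$ is contained in the orbit relation of the stabiliser $G_v$. We claim that $G_v$ is rigid whenever $\mu(A_v) > 0$. It is non-amenable by Lemma~\ref{reiter}. Suppose that it has an affine action without fixed points, and consider the induced $G$-space
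\[W = G \times_{G_v} \ell^2(G_v) \longrightarrow Gv.\]
The fibre $W_w$ over $w \in Gv$ is isomorphic to $\ell^2(G_w)$ with an affine action of $G_w$.

We lift $\phi$ to a map $\phi' \colon A \to (V \setminus Gv) \sqcup W$. Outside $\phi^{-1}(Gv)$, put $\phi' = \phi$. Partition $\phi^{-1}(Gv)$ into $\cS$-invariant Borel sets $D_w$, $w \in Gv$, such that every class in $D_w$ meets $A_w$. If $D_w$ is not null, then the restriction of $\cS$ to $D_w \cap A_w$ is a rigid subrelation of $\cR_{G_w}$. Proposition~\ref{fixed point}, applied to the group $G_w$, gives an equivariant map $\phi' \colon D_w \cap A_w \to W_w$ with countable image. It extends uniquely to an $\cS$-equivariant map on $D_w$.

Let $V'$ be the union of the orbits of the values of $\phi'$. It is a countable $G$-set with an equivariant map to $V$ that sends $\phi'$ to $\phi$. Two distinct points of $V'$ either have distinct images in $V$, or lie in the same fibre $W_w$. In both cases their common stabiliser is finite, so $V'$ is almost malnormal. The stabiliser of $\phi'(x)$ is always contained in that of $\phi(x)$. Moreover, $\phi'$ is constant on a subset of $A_v$ of positive measure, and some $g \in G_v$ moves its value there. So $m_g(\phi') < m_g(\phi) = m_g$, a contradiction. By Proposition~\ref{cohomology}, this proves the claim.

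Let $\Pi(x)$ be the unique element of $\cP(G)$ that contains the stabiliser of $\phi(x)$. Then $\Pi$ is $\cS$-equivariant. As each $P \in \cP(G)$ is self-normalising, the restriction of $\cS$ to $\Pi^{-1}(P)$ is contained in $\cR_P$.

Finally, suppose that a second equivariant map $\Pi'$ differs from $\Pi$ on a set of positive measure. Then there are $P \neq P'$ such that $\Pi = P$ and $\Pi' = P'$ on a set of positive measure. On this set, $\cS$ is contained in the orbit relation of $P \cap P'$. This group is finite by Proposition~\ref{maximal}, which contradicts the nowhere amenability of $\cS$.
\end{proof}

\section{Measure equivalence}
\label{section ME}

We conclude with the proofs of Theorem~\ref{main} and of the corollaries.

\subsection{Couplings}

A \emph{measure embedding} of $H$ into $G$ is a non-zero standard $\sigma$-finite measure space $(\Sigma, m)$ with a measure preserving action of $G \times H$, such that each factor acts freely with a Borel fundamental domain, and the measure $m(\Sigma/G)$ of the fundamental domain of $G$ is finite. If $m(\Sigma/H)$ is finite too, then $\Sigma$ is a \emph{measure equivalence}, of index $c = m(\Sigma/H)/m(\Sigma/G)$. In that case \cite[Th\'eor\`eme 6.3]{Gab} states that
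\begin{equation}
\label{proportionality}
\bt_n(H)\, m(\Sigma/G) = \bt_n(G)\, m(\Sigma/H) \qquad (n \in \N).
\end{equation}
Multiplying $\Sigma$ by a free probability measure preserving $(G \times H)$-space does not change the two covolumes. So we always assume that $G \times H$ acts freely. Then $G$ acts freely on $\Sigma/H$, and $H$ acts freely on $\Sigma/G$.

\begin{proposition}
\label{embedding}
Let $\Sigma$ be a measure embedding of $H$ into $G$, and let $Q < H$ be rigid. Then there is a Borel map $\Sigma \to \cP(G)$, unique up to null sets, that is $G$-equivariant and $Q$-invariant.
\end{proposition}

\begin{proof}
Intersecting translates of the two fundamental domains, we cover almost all of $\Sigma$ by countably many sets $U$ of finite positive measure that inject into both $\Sigma/G$ and $\Sigma/H$. Let $\cS_U$ be the restriction to $U$ of the orbit relation of $G \times Q$. Viewed in $\Sigma/G$, it is a restriction of the orbit relation of $Q$, so it is rigid. Viewed in $X = \Sigma/H$, it is a subrelation of $\cR_G$. So Theorem~\ref{main relations} gives a unique map $\Pi \colon U \to \cP(G)$ such that $\Pi(gq\sigma) = g\Pi(\sigma)g^{-1}$ whenever $\sigma$ and $gq\sigma$ lie in $U$. The same formula extends $\Pi$ to $(G \times Q)U$. Making these invariant sets disjoint gives a map defined on $\Sigma$. Uniqueness can be checked on each $U$.
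\end{proof}

\begin{theorem}[corresponding to Theorem~\ref{main}]
\label{coupling}
Let $\Sigma$ be a measure equivalence between $G$ and $H$. There is a Borel family of bijections $\Theta_\sigma \colon \cP(H) \to \cP(G)$, for $\sigma \in \Sigma$, such that
\begin{equation}
\label{equivariance}
\Theta_{gh\sigma}(hQh^{-1}) = g\,\Theta_\sigma(Q)\,g^{-1} \qquad (g \in G,\ h \in H).
\end{equation}
Each set $\Sigma_{P,Q} = \{\sigma : \Theta_\sigma(Q) = P\}$ is either null or a measure equivalence between $P$ and $Q$. Moreover, for fixed $Q$ and for fixed $P$ respectively,
\begin{equation}
\label{covolumes}
\sum_{[P] \in \cP(G)/G} m(\Sigma_{P,Q}/P) = m(\Sigma/G), \qquad \sum_{[Q] \in \cP(H)/H} m(\Sigma_{P,Q}/Q) = m(\Sigma/H).
\end{equation}
\end{theorem}

\begin{proof}
For each of the countably many $Q \in \cP(H)$, let $\sigma \mapsto \Theta_\sigma(Q)$ be the map from Proposition~\ref{embedding}. For $h \in H$, the map $\sigma \mapsto \Theta_{h\sigma}(hQh^{-1})$ is also $G$-equivariant and $Q$-invariant, so \eqref{equivariance} follows from uniqueness. Exchanging the roles of $G$ and $H$, we obtain maps $\Theta'_\sigma \colon \cP(G) \to \cP(H)$.

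For fixed $Q$, the map $\sigma \mapsto \Theta'_\sigma(\Theta_\sigma(Q))$ is $G$-invariant and $Q$-equivariant. So it pushes the measure on $\Sigma/G$ forward to a finite $Q$-invariant measure on $\cP(H)$, which must be supported on finite $Q$-orbits. By Proposition~\ref{maximal}, the only finite $Q$-orbit is $\{Q\}$. So $\Theta'_\sigma \circ \Theta_\sigma$ is the identity for almost every $\sigma$, and by symmetry $\Theta_\sigma$ is a bijection.

For fixed $Q$, the sets $\Sigma_{P,Q}$ partition $\Sigma$, and $g\Sigma_{P,Q} = \Sigma_{gPg^{-1},Q}$. Since $P$ is self-normalising, we get a fundamental domain for $G$ on $\Sigma$ by taking a fundamental domain for $P$ on $\Sigma_{P,Q}$, for one $P$ in each conjugacy class. This proves the first equality in \eqref{covolumes}. The second follows by symmetry, because $\Sigma_{P,Q} = \{\sigma : \Theta'_\sigma(P) = Q\}$. In particular, both $P$ and $Q$ have finite covolume on the $(P \times Q)$-invariant set $\Sigma_{P,Q}$.
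\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
By \eqref{covolumes}, for each $P$ there is a $Q$ such that $\Sigma_{P,Q}$ is not null, and conversely. This is the first item. Applying \eqref{proportionality} to the non-null sets $\Sigma_{P,Q}$ gives
\[\bt_n(Q)\, m(\Sigma_{P,Q}/P) = \bt_n(P)\, m(\Sigma_{P,Q}/Q).\]
For these pairs, $P \in \cC$ if and only if $Q \in \cC$. Summing over representatives $P, Q \in \cC$ of the conjugacy classes and using \eqref{covolumes} gives the second item.
\end{proof}

\subsection{Applications}

\begin{proof}[Proof of Corollary~\ref{no rigid}]
By Proposition~\ref{maximal}, the first condition says that $\cP(G)$ is empty. It implies the second by Proposition~\ref{embedding}, and the third by Theorem~\ref{main relations}. Conversely, a rigid subgroup of $G$ measure embeds into $G$, and its orbit relation in a free probability measure preserving action of $G$ is rigid.
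\end{proof}

\begin{proof}[Proof of Corollary~\ref{free factors}]
We first check that $P \in \cP(P * K)$. By the Kurosh subgroup theorem, a subgroup properly containing $P$ has the form $P * K'$ with $K'$ non-trivial. Consider the affine action of $P * K'$ in which $P$ fixes $0$ and $K'$ fixes $\delta_1$. The only fixed point of $P$ is $0$, and $K'$ does not fix it. So $P * K'$ is not rigid.

Theorem~\ref{main} now provides $Q \in \cP(H)$ measure equivalent to $P$, and $Q$ is almost malnormal by Proposition~\ref{maximal}. The three items hold for every group $Q$ measure equivalent to $P$, by \cite[Corollary 1.4]{Fur}, \cite[Theorem 3.1]{Fur} and \cite[Theorem 1.1]{Kida} respectively.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{rational}]
Let $P = \Mod$, $G = P * \Z$ and $d = 3g - 3$. The $\ell^2$-Betti numbers of $P$ vanish outside degree $d$, and $\bt_d(P) = |\chi(P)|$ is a positive rational number \cite[Appendix D]{KidaMem}. In particular $P$ is rigid. The non-zero $\ell^2$-Betti numbers of $G$ are $\bt_1(G) = 1$ and $\bt_d(G) = \bt_d(P)$. A non-amenable free product of two non-trivial groups has positive first $\ell^2$-Betti number. So by the Kurosh subgroup theorem, $\cP(G)$ is the conjugacy class of $P$.

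Let $c$ be the index of a measure equivalence from $G$ to $H$. By Theorem~\ref{main} and \cite[Theorem 1.1]{Kida}, each $Q \in \cP(H)$ has a homomorphism to $P$ whose kernel has finite order $k_Q$ and whose image has finite index $l_Q$. So $\bt_d(Q) = (l_Q/k_Q)\,\bt_d(P)$, and the second item of Theorem~\ref{main} gives
\[c = \sum_{[Q] \in \cP(H)/H} \frac{l_Q}{k_Q}.\]
If the $k_Q$ are bounded, then this convergent sum has finitely many terms, so $c$ is rational. If $H$ is torsion-free, then every $k_Q$ equals $1$, so $c$ is an integer. Both statements now follow from $\bt_n(H) = c\,\bt_n(G)$.
\end{proof}

\begin{remark}
\label{sum formula}
Fix $n \geq 2$. By Theorem~\ref{main} and \eqref{proportionality}, the validity of the formula
\[\bt_n(G) = \sum_{[P] \in \cP(G)/G} \bt_n(P)\]
depends only on the measure equivalence class of $G$. It holds for a free product of finitely many rigid groups and a free group, and therefore for every group measure equivalent to such a free product. It would be interesting to know whether it holds for all groups.
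\end{remark}

\footnotesize

\begin{thebibliography}{dSHHS21}

\bibitem[AG12]{AG}
A.~Alvarez and D.~Gaboriau, \emph{Free products, orbit equivalence and measure equivalence rigidity}, Groups Geom. Dyn. \textbf{6} (2012), 53--82.

\bibitem[AIM21]{AIM}
Y.~Arano, Y.~Isono, and A.~Marrakchi, \emph{Ergodic theory of affine isometric actions on Hilbert spaces}, Geom. Funct. Anal. \textbf{31} (2021), 1013--1094.

\bibitem[BLS99]{BLS}
I.~Benjamini, R.~Lyons, and O.~Schramm, \emph{Percolation perturbations in potential theory and random walks}, Random walks and discrete potential theory (Cortona, 1997), Cambridge Univ. Press, 1999, pp.~56--84.

\bibitem[CH10]{CH}
I.~Chifan and C.~Houdayer, \emph{Bass--Serre rigidity results in von Neumann algebras}, Duke Math. J. \textbf{153} (2010), 23--54.

\bibitem[dSHHS21]{dSHHS}
R.~de~Santiago, B.~Hayes, D.~J. Hoff, and T.~Sinclair, \emph{Maximal rigid subalgebras of deformations and $L^2$-cohomology}, Anal. PDE \textbf{14} (2021), 2269--2306.

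\bibitem[Doo49]{Doob}
J.~L. Doob, \emph{Application of the theory of martingales}, Le calcul des probabilit\'es et ses applications, CNRS, Paris, 1949, pp.~23--27.

\bibitem[FFS26]{FFS}
F.~Fournier-Facio and R.~Sauer, \emph{Kazhdan groups of dimension $16$ with prescribed second $\ell^2$-Betti number}, arXiv:2601.00074, 2026.

\bibitem[Fur99]{Fur}
A.~Furman, \emph{Gromov's measure equivalence and rigidity of higher rank lattices}, Ann. of Math. (2) \textbf{150} (1999), 1059--1081.

\bibitem[Gab02]{Gab}
D.~Gaboriau, \emph{Invariants $\ell^2$ de relations d'\'equivalence et de groupes}, Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{95} (2002), 93--150.

\bibitem[GL09]{GL}
D.~Gaboriau and R.~Lyons, \emph{A measurable-group-theoretic solution to von Neumann's problem}, Invent. Math. \textbf{177} (2009), 533--540.

\bibitem[IPP08]{IPP}
A.~Ioana, J.~Peterson, and S.~Popa, \emph{Amalgamated free products of weakly rigid factors and calculation of their symmetry groups}, Acta Math. \textbf{200} (2008), 85--153.

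\bibitem[Kai97]{Kai}
V.~A. Kaimanovich, \emph{Amenability, hyperfiniteness, and isoperimetric inequalities}, C. R. Acad. Sci. Paris S\'er. I Math. \textbf{325} (1997), 999--1004.

\bibitem[KM04]{KM}
A.~S. Kechris and B.~D. Miller, \emph{Topics in orbit equivalence}, Lecture Notes in Mathematics, vol.~1852, Springer, Berlin, 2004.

\bibitem[Kid08]{KidaMem}
Y.~Kida, \emph{The mapping class group from the viewpoint of measure equivalence theory}, Mem. Amer. Math. Soc. \textbf{196} (2008), no.~916.

\bibitem[Kid10]{Kida}
Y.~Kida, \emph{Measure equivalence rigidity of the mapping class group}, Ann. of Math. (2) \textbf{171} (2010), 1851--1901.

\bibitem[PT11]{PT}
J.~Peterson and A.~Thom, \emph{Group cocycles and the ring of affiliated operators}, Invent. Math. \textbf{185} (2011), 561--592.

\end{thebibliography}

\end{document}
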